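\documentclass[12pt]{article}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{theo}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{Le}{Lemma}
\newtheorem{asum}{Assumption}
\newtheorem{rema}{Remark}
\newtheorem{algo}{Algorithm}
\DeclareMathOperator*{\avg}{avg}
\DeclareMathOperator{\fit}{fit}
\newcommand{\E}{\mathbb{E}}
\newcommand{\smin}{\sigma_{\min}}

\title{\bf Alternating Minimization from a Random Start:\\ Global Convergence for Functional SVD\\ and Matrix Completion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Low-rank models for irregularly observed trajectories and incomplete matrices are routinely fitted by alternating least squares. In its plain form, the method starts at random, reuses the same data at every step and places no constraint on the iterates. Existing guarantees for completion at general rank require a good initial value, together with fresh samples or additional regularization. We prove that the plain method converges globally. It exactly recovers an $n\times n$ matrix from $n^{1+o(1)}$ random entries whenever the rank, incoherence and condition number are $n^{o(1)}$. The same theorem covers heterogeneous trajectories observed with noise in continuous time. With $m$ observations per subject and $d$ time bins, the fit stays near zero for about $\log d/\log m$ half-steps, reaches the signal within three more, and then converges linearly. Its limit attains the oracle mean squared error, including the leading constant. For Sobolev singular functions of order $q$ and Gaussian noise, it estimates their span at the optimal rate $(nm)^{-q/(2q+1)}$.
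\end{abstract}

\section{Introduction}

Longitudinal studies, epidemic surveillance systems and electronic health records produce many trajectories, each seen at its own irregular times. The trajectories need not come from a common population, but they are often combinations of a few shared temporal patterns. \citet{tan} formalize this through the functional singular value decomposition (FSVD),
\begin{equation*}
X_i(t)=\sum_{k=1}^r\rho_ka_{ik}\phi_k(t),\qquad i=1,\dots,n.
\end{equation*}
Estimation of this decomposition arises in two forms.
\begin{itemize}
\item {\it Irregular trajectories}: subject $i$ is measured with noise at about $m$ random times. The singular functions $\phi_k$ are wanted at a resolution much finer than any one subject provides.
\item {\it Incomplete matrices}: the times lie on a grid, and most entries of the subject-by-time matrix are missing. Without smoothness along the grid, this is the matrix completion problem.
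\end{itemize}

In both settings, a standard method is alternating minimization. One regresses the data on the current functions to update the scores, and then on the current scores to update the functions \citep{gabriel,koren,nie,tan}. The objective is nonconvex. For this reason \citet{tan} initialize their algorithm by a separate matrix completion step, although their simulations find that repeated random starts do equally well. Whether the plain iteration succeeds from a random start is a basic question about this method. To our knowledge, it has been open even for noiseless matrix completion.

We answer the question for general rank, with a sample size within a factor $n^{o(1)}$ of the minimum. For fixed rank, incoherence and condition number, it suffices to have
\begin{equation*}
m\ \geq\ \exp\big(C\sqrt{\log n\,\log\log n}\big)
\end{equation*}
observations per subject. The algorithm uses one Gaussian start, and involves no sample splitting, trimming, penalty or step size. We determine the time at which it finds the signal to within three half-steps, and we identify the first-order error of its limit.

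The difficulty is that a random start in dimension $d$ has correlation about $d^{-1/2}$ with the signal, whereas each half-step makes a sampling error of order $m^{-1/2}$. When $m\ll d$, the error is far larger than the signal, and it depends on all earlier iterates. Our proof rests on three observations. First, in a suitable basis, a half-step is a power iteration plus a nonlinear term that carries an extra factor of about $m^{-1/2}$. Second, the error in the signal directions is an odd Lipschitz function of the start, so Gaussian concentration makes it much smaller than its worst-case size. Third, the influence of one subject or time bin can be tracked in $\ell_1$ as well as in $\ell_2$. The $\ell_1$ bound keeps this influence from being amplified along with the signal.

\subsection{Related Work}

\paragraph*{Functional SVD and Functional PCA.}
\citet{tan} analyze the first component of a penalized alternating scheme. Their argument constrains every iterate to have size comparable to the leading singular value, and their error bound contains a term $m^{-q/(2q+1)}$ that does not decrease with $n$. Related decompositions are studied by \citet{nie}, \citet{han} and \citet{zhao}. For independent and identically distributed curves, covariance-based estimators have a well-developed minimax theory \citep{hall,yan}. Our subject is the behavior of the alternating iteration itself, with deterministic scores.

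\paragraph*{Comparison with Existing Theory for Alternating Minimization.}
Table~\ref{tab} lists the closest results; see \citet{chi} for a survey. The guarantees for completion at general rank use a spectral start and modify the iteration. The guarantees from a random start concern rank one and Gaussian measurements, where the entries of the iterates need no control.

\begin{table}[h]
\centering\footnotesize
\caption{Convergence guarantees for alternating minimization.}\label{tab}
\begin{tabular}{lllll}
\hline
Reference & Model & Rank & Start & Modification\\
\hline
\citet{jain,hardt} & completion & general & spectral & fresh samples\\
\citet{sun} & completion & general & spectral & added penalty\\
\citet{gamarnik} & completion, positive entries & one & positive & none\\
\citet{lee} & Gaussian sensing & one & random & none\\
\citet{chandra} & Gaussian sensing & one & random & fresh samples\\
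This article & completion, trajectories & general & random & none\\
\hline
\end{tabular}
\end{table}

Other algorithms need fewer samples than our theorem does. Polylogarithmically many entries per row suffice for nuclear norm minimization \citep{recht}, for local search with an incoherence penalty \citep{ge}, and for gradient descent from a spectral start \citep{ma}. For symmetric matrices, gradient descent from a very small start is analyzed by \citet{kim} and \citet{fattahi}. A small start cannot help alternating least squares, whose fits do not depend on the scale of the start.

\paragraph*{Sources of the Proof Techniques.}
The view of alternating minimization as a perturbed power method is due to \citet{jain} and \citet{hardt}. Leave-one-out control of nonconvex iterates follows \citet{ma}. \citet{chenrandom} use a different sign symmetry, acting on the measurements, to follow a weak initial signal in phase retrieval. The oracle error bound appears in \citet{candes}, and \citet{cheninf} attain it with debiased estimators.

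\paragraph*{Organization}
Section~\ref{sec:model} gives the model and the algorithm. Section~\ref{sec:theory} states the results, and Section~\ref{sec:dis} discusses their limits. All proofs are in Appendix~\ref{app}.

\section{Alternating Minimization for Heterogeneous Trajectories}\label{sec:model}

For a collection $B=(B_1,\dots,B_n)$ of functions on $[0,1]$, put $\|B\|_F^2=n^{-1}\sum_i\int_0^1B_i^2$, with inner product $\langle\cdot,\cdot\rangle_F$. Fix integers $q\geq1$ and $2\leq d\leq n$, and a number $m\geq2$. Divide $[0,1]$ into $d$ equal bins. Let $\mathcal V$ be the space of functions that are polynomials of degree less than $q$ on each bin.

\subsection{Model}

The trajectories $X_1,\dots,X_n$ are deterministic. An observation $e$ consists of a subject $i(e)$, a time $T_e$ and a response
\begin{equation*}
Y_e=X_{i(e)}(T_e)+\varepsilon_e .
\end{equation*}
A \emph{cell} is a pair formed by a subject and a bin. Let $M_i$ be the orthogonal projection of $X_i$ onto $\mathcal V$, and put $\zeta_e=Y_e-M_{i(e)}(T_e)$.

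\begin{asum}\label{A1}
The numbers of observations in the $nd$ cells are independent, and are all Bernoulli or all Poisson with mean $p=m/d$. Given these numbers, the pairs $(T_e,\varepsilon_e)$ are independent, with a law depending only on the cell. The time $T_e$ is uniform on its bin, and $\E(\varepsilon_e\mid T_e)=0$.
\end{asum}

\begin{asum}\label{A2}
$M_i=\sum_{k=1}^r\rho_ka_{ik}\phi_k$, where $\kappa=\rho_1\geq\dots\geq\rho_r=1$ and
\[
\frac1n\sum_ia_{ik}a_{il}=\int_0^1\phi_k\phi_l=\mathbb I(k=l),\qquad
\max_i\sum_ka_{ik}^2\leq\mu r,\qquad \sup_t\sum_k\phi_k(t)^2\leq\mu r .
\]
\end{asum}

\begin{asum}\label{A3}
$\E\{\exp(|\zeta_e|/\sigma)\mid T_e\}\leq2$ for all $e$. The value $\sigma=0$ means that every $\zeta_e$ is zero.
\end{asum}

Thus $m$ is the expected number of observations per subject, $\mu$ is the incoherence and $\kappa$ is the condition number. The choice $\rho_r=1$ only fixes the unit of measurement. With Poisson counts, each subject is observed along a Poisson process of rate $m$, whatever $d$ is. With Bernoulli counts, $q=1$ and $X=M$, we obtain the standard model of matrix completion.

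\subsection{Algorithm}

We minimize
\begin{equation}\label{obj}
\sum_e\Big\{Y_e-\sum_{k=1}^r\alpha_{i(e)k}f_k(T_e)\Big\}^2,\qquad \alpha\in\mathbb R^{n\times r},\quad f_1,\dots,f_r\in\mathcal V .
\end{equation}

\begin{algo}[Alternating Minimization from a Random Start]\label{alg}
Draw $f_1,\dots,f_r$ with independent standard normal coefficients in an orthonormal basis of $\mathcal V$. For $h=0,1,2,\dots$, perform the following half-step.
\begin{enumerate}
\item If $h$ is even, minimize \eqref{obj} over $\alpha$. If $h$ is odd, minimize it over $f_1,\dots,f_r$.
\item Record the fit $\hat M^{(h)}_i=\sum_k\alpha_{ik}f_k$, $i=1,\dots,n$.
\end{enumerate}
\end{algo}

\begin{rema}[Relation to the FSVD Algorithm]
Algorithm~\ref{alg} differs from the procedure of \citet{tan} in three ways. It smooths through the space $\mathcal V$ in place of a roughness penalty. It fits all $r$ components jointly in place of successive deflation. It also initializes the functions, where they initialize the scores. For $q=1$ it is ordinary alternating least squares for matrices, started on the shorter side.
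\end{rema}

\section{Theory of Alternating Minimization}\label{sec:theory}

\subsection{Global Convergence}

Let $\mathbb T\subset\mathcal V^n$ be the tangent space at $M$. It consists of the collections $B_i=\sum_k(a_{ik}f_k+\alpha_{ik}\phi_k)$ with $f_k\in\mathcal V$ and $\alpha_{ik}\in\mathbb R$, and it has dimension $r(n+qd-r)$. Let $\mathcal P_{\mathbb T}$ be the orthogonal projection onto it. Define the noise term $R\in\mathcal V^n$ by
\begin{equation}\label{defR}
\langle R,B\rangle_F=\frac1{nm}\sum_e\zeta_eB_{i(e)}(T_e),\qquad B\in\mathcal V^n .
\end{equation}
Finally, put $h_*=\lceil\log d/\log m\rceil$.

\begin{theo}[Global Convergence from a Random Start]\label{main}
There is an absolute constant $C_0$ with the following property. Suppose that Assumptions~\ref{A1}--\ref{A3} hold, and that
\begin{equation}\label{cond}
(\log m)^2\geq C_0\log(md)\log\Lambda\qquad\text{for some}\quad \Lambda\geq2qr\mu\kappa(1+\sigma)\log(nm).
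\end{equation}
Then, on an event $\mathcal E$ of probability at least $1-1/\Lambda$, every half-step of Algorithm~\ref{alg} has a unique solution, the fits converge to a limit $\hat M$, and the following statements hold.
\begin{itemize}
\item[a.] $\|\hat M^{(h)}\|_F\leq m^{-1/3}$ for $0\leq h\leq h_*-2$.
\item[b.] $\|\hat M^{(h)}-\hat M\|_F\leq m^{-1/200}\,m^{-(h-h_*-1)/3}$ for all $h\geq h_*+1$.
\item[c.] $\|\hat M-M-\mathcal P_{\mathbb T}R\|_F\leq\sigma m^{-0.99}$. In particular, $\hat M=M$ if $\sigma=0$.
\end{itemize}
\end{theo}

Since $\|M\|_F\geq1$, parts a and b describe an abrupt transition. The fit has captured almost nothing at half-step $h_*-2$, and it is close to its limit at half-step $h_*+1$. The numerical exponents have not been optimized.

\subsection{Matrix and Functional Completion}

Put $C_1=2\sqrt{C_0}$.

\begin{coro}[Exact Matrix Completion]\label{exact}
Let $M$ be an $n\times d$ matrix, $2\leq d\leq n$, with rank $r$, incoherence $\mu$ and condition number $\kappa$. Reveal each entry independently with probability $p$, where
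\[
m=pd\geq\exp\Big\{C_1\sqrt{\log n\,\log(4\mu r\kappa\log n)}\Big\}.
\]
With probability at least $1-1/\log n$, alternating least squares from a Gaussian start converges to $M$. For every $\epsilon\in(0,1)$, its relative Frobenius error is at most $\epsilon$ once $h\geq h_*+1+3\log(1/\epsilon)/\log m$.
\end{coro}

If $\mu r\kappa=n^{o(1)}$, this asks for $n^{1+o(1)}$ entries. The exponent is optimal, because every row must be observed.

\begin{coro}[Oracle Error of the Limit]\label{noisy}
In Theorem~\ref{main}, suppose that $\E(\zeta_e^2\mid T_e)\leq\sigma_0^2$ for all $e$. Then
\[
\Big\{\E\big(\|\hat M-M\|_F^2\,\mathbb I_{\mathcal E}\big)\Big\}^{1/2}\leq\sigma_0\sqrt{\frac{r(n+qd-r)}{nm}}+\sigma m^{-0.99}.
\]
\end{coro}

The square of the first term is the noise variance times the number of free parameters, divided by the expected sample size. This is the benchmark for an oracle that knows $\mathbb T$ \citep{candes}. It contains no factor depending on $\mu$, $\kappa$ or $\log n$. The second term is of smaller order when $\sigma/\sigma_0$ is bounded.

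\subsection{Singular Functions}

The completion error is dominated by the $nr$ unknown scores. The shared functions are estimated much more accurately.

\begin{theo}[Rate for the Singular Functions]\label{sing}
Fix $q$, $r$ and $C_*$. Suppose that $X$ has an FSVD of rank $r$, with the orthonormality convention of Assumption~\ref{A2}. Let its singular values lie in $[1,C_*]$, and let its scores and the $\mathcal W_2^q$ Sobolev norms of its singular functions be bounded by $C_*$. Subjects are observed along independent Poisson processes of rate $m$. The errors are independent of each other and of the times, and are $N(0,\sigma_i^2)$ for subject $i$, with $\sigma_i\leq C_*$. Assume that
\[
\exp\big(C_1\sqrt{\log n\,\log\log n}\big)\leq m\leq n,\qquad d=\lceil(nm)^{1/(2q+1)}\rceil .
\]
Let $P$ and $\hat P$ be the orthogonal projections onto $\operatorname{span}(X_1,\dots,X_n)$ and $\operatorname{span}(\hat M_1,\dots,\hat M_n)$. Then, as $n\to\infty$,
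\[
\|\hat P-P\|_{\rm HS}=O_P\big\{(nm)^{-q/(2q+1)}\big\},\qquad \|\hat M-X\|_F=O_P(m^{-1/2}).
\]
\end{theo}

\begin{rema}[Optimality]
The first rate is the minimax rate for one regression function observed $nm$ times \citep{stone}, so it could not be improved if the scores were known. The second is the parametric rate for each subject's scores, so it could not be improved if the singular functions were known.
\end{rema}

\section{Discussions}\label{sec:dis}

Plain alternating minimization finds a low-rank signal from a random start, converges quickly, and has an efficient limit. In the range \eqref{cond}, a separate initialization procedure is therefore unnecessary.

The form of \eqref{cond} has a simple source. The proof loses a fixed power of $\Lambda$ at each of $O(h_*)$ half-steps, and the total loss must stay below a small power of $m$. We do not know whether polylogarithmic $m$ suffices for the unmodified iteration, and our constants are too large to give guidance at small sample sizes. We also assume that the rank is known and that the sampling is uniform. Penalized smoothing, deflation, and the subject--feature--time arrays raised by \citet{tan} remain to be analyzed from a random start.

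\appendix
\section{Technical Proof}\label{app}

\paragraph*{Preliminary}
The bins form side $0$ and the subjects form side $1$. Side $h$ means side $h\bmod2$. A bin or a subject is called a \emph{line}, and its data are the observations in its cells. We write $|\cdot|$ for the Frobenius norm of a matrix and $\avg$ for an average over a side.

On each bin, let $\psi(t)\in\mathbb R^q$ be the Legendre basis, orthonormal for the uniform law on that bin. Then $|\psi(t)|\leq q$. An \emph{array} $Z=(z_i)$ on side $0$ has blocks $z_i\in\mathbb R^{q\times r}$, and represents the $r$ functions with values $\psi(t)^\top z_i$ on bin $i$. An array on side $1$ has blocks $z_i\in\mathbb R^{1\times r}$, and represents scores. Put
\[
\|Z\|_s=\big(\avg_i|z_i|^s\big)^{1/s}\ \ (s=1,2),\qquad \|Z\|_\infty=\max_i|z_i|,\qquad \langle Z,Z'\rangle=\avg_iz_i^\top z_i'\in\mathbb R^{r\times r}.
\]
Let $\Gamma(Z)=\langle Z,Z\rangle$ and $\smin(Z)=\lambda_{\min}\{\Gamma(Z)\}^{1/2}$.

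For $B\in\mathcal V^n$, a subject $i$ and a bin $j$, let $B_{ji}\in\mathbb R^{q\times1}$ hold the coefficients of $B_i$ on bin $j$, and let $B_{ij}=B_{ji}^\top$. Summing over the observations in that cell, define
\[
A_{ji}=\frac1p\sum_eY_e\psi(T_e),\qquad N_{ji}=N_{ij}=\frac1p\sum_e\psi(T_e)\psi(T_e)^\top-I_q,\qquad W=A-M.
\]
The blocks of $R$ are $R_{ji}=p^{-1}\sum_e\zeta_e\psi(T_e)$, so $A_{ji}=(I_q+N_{ji})M_{ji}+R_{ji}$. The blocks of $W$, $N$ and $R$ are centered, and are independent across cells.

From now on, $i$ runs over the side on which an array lives and $j$ runs over the opposite side. A collection $B$ acts on arrays by $(BZ)_j=\avg_iB_{ji}z_i$. Its actions on the two sides are adjoint, and have Hilbert--Schmidt norm $\|B\|_F$. Let $S_0$ and $S_1$ be the arrays of the $\phi_k$ and the $a_{ik}$, let $S_h=S_{h\bmod 2}$, and let $\Sigma=\operatorname{diag}(\rho_k)$. For $Z$ on side $h$,
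\begin{equation}\label{MZ}
MZ=S_{h+1}\Sigma\langle S_h,Z\rangle .
\end{equation}

When $Z$ is held fixed, the normal equation for the new block $v$ on line $j$ is
\[
G_jv=(AZ)_j,\qquad G_jv=v\Gamma(Z)+H_j(Z)v .
\]
Here $H_j(Z)v=\avg_ivz_i^\top N_{ij}z_i$ if $Z$ is on side $0$, and $H_j(Z)v=\avg_iN_{ij}vz_i^\top z_i$ if $Z$ is on side $1$. We regard $G_j$ and $H_j$ as symmetric matrices acting on the entries of $v$, and apply the norms $\|\cdot\|_s$ also to $H=(H_j)$. Let $F(Z)_j=G_j^{-1}(AZ)_j$. The resulting fit, $\fit(Z)$, has blocks $F(Z)_jz_i^\top$. The normal equations give
\begin{equation}\label{gauge}
F(Z)\Gamma(Z)=AZ+Q(Z)=MZ+E(Z),
\end{equation}
where
\[
Q(Z)_j=-H_jG_j^{-1}(AZ)_j,\qquad E(Z)=WZ+Q(Z).
\]
We set $Q(Z)_j=0$ if $G_j$ is singular. With $\eta=m^{-1/2}$, define
\[
\Psi(Z)=\eta^{-1}\{AZ+Q(Z)\},\qquad Z_{h+1}=\Psi(Z_h),
\]
where $Z_0$ is the start, scaled to have standard normal entries. The map $\Psi$ is odd. For invertible $\Theta\in\mathbb R^{r\times r}$, we have $F(Z\Theta)=F(Z)\Theta^{-\top}$ and $\fit(Z\Theta)=\fit(Z)$. Hence $\hat M^{(h)}=\fit(Z_h)$, as long as all the matrices $G_j$ and $\Gamma$ met so far are invertible.

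We use the parameters
\[
K=\Lambda^{c_1},\qquad b=m^{1/1000},\qquad D=b^{30},\qquad s_h=\eta^{-h}d^{-1/2}.
\]
The absolute constant $c_1$ is chosen large enough for the lemmas below. In particular, $K\geq100$, and $K$ bounds $\sigma$, $\mu r\kappa$ and $\|S_h\|_\infty$. By \eqref{MZ} and Bessel's inequality,
\begin{equation}\label{Mbound}
\|MZ\|_\infty\leq K\min\{|\langle S_h,Z\rangle|,\|Z\|_1\},\qquad |\langle S_h,Z\rangle|\leq\|Z\|_2 .
\end{equation}
Take $C_0=40000c_1$. Since $1\leq h_*\leq\log(md)/\log m$, condition \eqref{cond} and the definition of $b$ give
\begin{equation}\label{scales}
K^{40h_*}\leq b,\qquad \eta=b^{-500}.
\end{equation}
We use \eqref{scales} throughout to compare powers of $K$, $b$, $D$ and $\eta$.

An array is \emph{regular} if
\[
\|Z\|_\infty\leq D,\qquad \Gamma(Z)\succeq D^{-1}I,\qquad \|H(Z)\|_\infty\leq D\eta .
\]
It is \emph{quiet} if it is regular and $\|AZ\|_\infty\leq D\eta$. For a regular array,
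\begin{equation}\label{Qsize}
G_j\succeq(2D)^{-1}I,\qquad |Q(Z)_j|\leq2D^2\eta\,|(AZ)_j| .
\end{equation}

\subsection{Lemmas for Theorem~\ref{main}}

The following six lemmas are proved in Section~\ref{other}. For two arrays on the same side, we write $\Delta=Z-Z'$.

\begin{Le}[Concentration]\label{data}
(a) With probability at least $1-1/(4\Lambda)$, the following hold. No line has more than twice its expected number of observations, and $\|A\|_F^2\geq1/(4p)$. Moreover, for all $Z,Z'$, with $u=\max(\|Z\|_\infty,\|Z'\|_\infty)$,
\begin{equation}\label{ops}
\|W\Delta\|_{s'}\leq K\lambda\|\Delta\|_s,\qquad \|H(Z)-H(Z')\|_{s'}\leq K\lambda u\|\Delta\|_s
\end{equation}
whenever $(s,s',\lambda)$ is $(1,1,1)$, $(\infty,\infty,1)$, $(2,2,\eta)$ or $(2,\infty,\eta\sqrt d)$.

(b) For a fixed array $Z$ and a line $j$ on the opposite side, with probability at least $1-(nm)^{-10}$,
\begin{equation}\label{fixed}
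|(WZ)_j|\leq K\eta\|Z\|_\infty,\qquad |H_j(Z)|\leq K\eta\|Z\|_\infty^2,\qquad |(RZ)_j|\leq K\sigma\eta\|Z\|_\infty .
\end{equation}
\end{Le}

In the remaining lemmas, the data are fixed and satisfy Lemma~\ref{data}(a). Probabilities refer to $Z_0$. The matrix $g=\sqrt d\,\langle S_0,Z_0\rangle$ has independent standard normal entries.

\begin{Le}[The Start]\label{start}
With probability at least $1-1/(4\Lambda)$, we have $\|Z_0\|_\infty\leq K$ and $|g|\leq K$, and each of $\smin(g)$, $\smin(Z_0)$ and $\smin(\eta^{-1}AZ_0)$ is at least $2/K$.
\end{Le}

\begin{Le}[Stability]\label{lip}
If $Z$ and $Z'$ are quiet, then $\|E(Z)-E(Z')\|_2\leq2D^3\eta\|\Delta\|_2$ and
\[
\|\Psi(Z)-\Psi(Z')\|_1\leq3K\eta^{-1}\|\Delta\|_1,\qquad
\|\Psi(Z)-\Psi(Z')\|_2\leq2K\eta^{-1}\|\Delta\|_1+2K\|\Delta\|_2 .
\]
\end{Le}

\begin{Le}[Growth of the Signal]\label{signal}
With probability at least $1-1/(4\Lambda)$, the following holds for all $h\leq h_*$. If $Z_0,\dots,Z_{h-1}$ are quiet, then
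\[
\big|s_h^{-1}\langle S_h,Z_h\rangle-\Sigma^hg\big|\leq D^5\eta .
\]
\end{Le}

\begin{Le}[No Loss of Rank]\label{rank}
Suppose that the conclusion of Lemma~\ref{start} holds. If $h\leq h_*$ and $Z_0,\dots,Z_{h-1}$ are quiet, then $\smin(Z_h)\geq K^{-3h-1}$.
\end{Le}

Near the signal we use a different basis. For $V$ on side $h$, let $\mathcal N(V)=V\langle S_h,V\rangle^{-1}$. Put $\Phi(Z)=\mathcal N\{F(Z)\}$, $J=K^{10}$ and
\[
\mathcal B_h=\{Z:\ \langle S_h,Z\rangle=I,\ \|Z-S_h\|_\infty\leq1/b\}.
\]

\begin{Le}[Behavior near the Signal]\label{local}
(a) Let $\smin(\Theta)\geq1$. On $\{V:\|V\|_\infty\leq1/2\}$, the map $V\mapsto\mathcal N(S_h\Theta+V)$ is well defined, sends $0$ to $S_h$, and is $K^2$-Lipschitz in both $\|\cdot\|_2$ and $\|\cdot\|_\infty$.

(b) Suppose that \eqref{fixed} holds for $S_0$, $S_1$ and all $j$. Then
\begin{equation}\label{center}
\|E(S_h)\|_\infty\leq2K^2\sigma\eta,\quad \|E(S_h)-RS_h\|_2\leq2K^5\sigma\eta^2,\quad \|\Phi(S_h)-S_{h+1}\|_\infty\leq K^5\sigma\eta .
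\end{equation}
For $Z,Z'\in\mathcal B_h$, we have $\Gamma(Z)\succeq I$ and $G_j\succeq I/2$, the array $\Phi(Z)$ is well defined, and
\begin{align*}
\|E(Z)-E(Z')\|_2&\leq K^8\eta\|\Delta\|_2,& \|\fit(Z)-\fit(Z')\|_F&\leq J\|\Delta\|_2,\\
\|\Phi(Z)-\Phi(Z')\|_2&\leq J\eta\|\Delta\|_2,& \|\Phi(Z)-\Phi(Z')\|_\infty&\leq J\|\Delta\|_\infty .
\end{align*}
\end{Le}

\subsection{Proof of Theorem~\ref{main}}

\begin{proof}
For a line $l$, let $\Pi_l$ replace block $l$ of an array by zero. It leaves arrays on the other side unchanged. Define
\[
Z_0^l=\Pi_lZ_0,\qquad Z_{h+1}^l=\Pi_l\Psi(Z_h^l).
\]
Block $j$ of $\Psi(Z)$ uses only the data of line $j$, and it does not use cell $(i,j)$ when $z_i=0$. Therefore the whole sequence $(Z_h^l)_h$ is independent of the data of line $l$.

Apply Lemma~\ref{data}(b) conditionally and take a union bound. With probability at least $1-1/(4\Lambda)$, \eqref{fixed} holds for the pairs $(Z_h^j,j)$ and $(S_h,j)$, for all $h\leq h_*$ and all $j$ on side $h+1$. Let $\mathcal E$ be the intersection of this event with those of Lemmas~\ref{data}(a), \ref{start} and \ref{signal}. Its probability is at least $1-1/\Lambda$. The rest of the proof is deterministic on $\mathcal E$.

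Let $\tau$ be the first $h$ with $s_h\geq b^{10}$. Since $s_{h_*-1}<1$ and $s_{h_*+1}\geq\sqrt m$, we have $\tau\in\{h_*,h_*+1\}$.

\medskip\noindent\textbf{Step 1: The iterates stay spread out.}
Put $K_h=K^{2h+2}$, so that $100KK_h\leq b$ for $h\leq h_*$. Define
\[
u_h=\max_l\max\big\{\|Z_h\|_\infty,\ \|Z_h^l\|_\infty,\ \sqrt d\,\|Z_h-Z_h^l\|_2\big\},\qquad v_h=\sqrt d\,\max_l\|Z_h-Z_h^l\|_1 .
\]
We prove by induction that, for $0\leq h\leq\tau-1$,
\begin{equation}\label{ind}
Z_0,\dots,Z_{h-1}\text{ are quiet},\qquad u_h\leq K_h(1+s_h),\qquad v_h\leq K_hs_h .
\end{equation}
Lemma~\ref{start} gives $u_0\leq K$ and $v_0\leq K/\sqrt d=Ks_0$.

Assume \eqref{ind} for some $h\leq\tau-1$. Then $u_h\leq b^{11}$. Lemmas~\ref{start} and \ref{signal} give
\begin{equation}\label{sig}
|\langle S_h,Z_h\rangle|\leq K_hs_h,\qquad \smin(\langle S_h,Z_h\rangle)\geq s_h/K .
\end{equation}
Let $Z$ be $Z_h$ or any $Z_h^l$. For every $j$, we have $\|Z-Z_h^j\|_2\leq2u_h/\sqrt d$. Combine \eqref{fixed} for $(Z_h^j,j)$ with the last case of \eqref{ops} to obtain
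\begin{equation}\label{rows}
\|WZ\|_\infty\leq3K\eta u_h,\qquad \|H(Z)\|_\infty\leq3K\eta u_h^2\leq D\eta .
\end{equation}
By \eqref{Mbound} and \eqref{sig}, $\|MZ\|_\infty\leq KK_hs_h+Kv_h\leq2KK_hs_h$. Since $s_h=\eta s_{h+1}$,
\begin{equation}\label{AZ}
\|AZ\|_\infty\leq5KK_h\eta(1+s_{h+1}).
\end{equation}
Lemma~\ref{rank} and \eqref{rows} show that $Z_h$ is regular.

Now suppose that $h\leq\tau-2$. Then $s_{h+1}<b^{10}$, so the right side of \eqref{AZ} is at most $D\eta$. Also $d^{-1/2}=\eta s_1\leq b^{10}\eta$, and hence
\[
\smin(Z_h^l)\geq K^{-3h-1}-u_h/\sqrt d\geq K^{-3h-1}-b^{21}\eta\geq1/b .
\]
Thus $Z_h$ and all the $Z_h^l$ are quiet. By \eqref{Qsize} and \eqref{AZ}, the norms $\|Z_{h+1}\|_\infty$ and $\|Z_{h+1}^l\|_\infty$ are at most $w=10KK_h(1+s_{h+1})$. Write
\[
Z_{h+1}-Z_{h+1}^l=(Z_{h+1}-\Pi_lZ_{h+1})+\Pi_l\{\Psi(Z_h)-\Psi(Z_h^l)\}.
\]
The first term has at most one nonzero block, and both sides have at least $d$ lines. Lemma~\ref{lip} therefore gives
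\begin{align*}
u_{h+1}&\leq w+2K\eta^{-1}v_h+2Ku_h\leq14KK_h(1+s_{h+1}),\\
v_{h+1}&\leq w/\sqrt d+3K\eta^{-1}v_h\leq23KK_hs_{h+1}.
\end{align*}
The last inequality uses $(1+s_{h+1})/\sqrt d\leq2s_{h+1}$. This proves \eqref{ind} for $h+1$.

For $h\leq\tau-2$, quietness gives $\|\hat M^{(h)}\|_F\leq\|F(Z_h)\|_\infty\|Z_h\|_\infty\leq2D^3\eta\leq m^{-1/3}$. This proves part a.

\medskip\noindent\textbf{Step 2: Arrival near the signal.}
Take $h=\tau-1$. The array $Z_h$ is regular, and $s_h\geq b^{10}\eta$. By \eqref{Qsize}, \eqref{rows} and \eqref{AZ},
\[
s_h^{-1}\|E(Z_h)\|_\infty\leq3KK_h(b^{-10}+\eta)+20KK_hD^2\eta\leq b^{-9}.
\]
Now $\eta Z_\tau=S_\tau\Sigma\langle S_h,Z_h\rangle+E(Z_h)$. By \eqref{sig}, $Z_\tau$ has the same column space as $S_\tau+V$ for some $V$ with $\|V\|_\infty\leq Kb^{-9}$. Lemma~\ref{local}(a) shows that $U_\tau=\mathcal N(Z_\tau)$ satisfies $\|U_\tau-S_\tau\|_\infty\leq b^{-7}$.

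\medskip\noindent\textbf{Step 3: Linear convergence.}
Let $U_{h+1}=\Phi(U_h)$ and $e_h=\|U_h-S_h\|_\infty$ for $h\geq\tau$. The map $\Phi$ may expand in $\|\cdot\|_\infty$. We show that its contraction in $\|\cdot\|_2$ takes over before the iterates can leave $\mathcal B_h$.

If $U_h\in\mathcal B_h$, Lemma~\ref{local} gives
\begin{equation}\label{erec}
e_{h+1}\leq J(e_h+b^{-7}).
\end{equation}
Hence $e_{\tau+k}\leq(2J)^kb^{-7}\leq b^{-6}$ for $0\leq k\leq h_*+2$. Let $h>\tau+h_*+2$, and suppose that $U_k\in\mathcal B_k$ for $\tau\leq k<h$. Contraction gives
\begin{equation}\label{cauchy}
\|U_{k+2}-U_k\|_2\leq2b^{-6}(J\eta)^{k-\tau},\qquad \tau\leq k\leq h-2 .
\end{equation}
On side $0$ we have $\|\cdot\|_\infty\leq\sqrt d\,\|\cdot\|_2$, and $\sqrt d\,\eta^{h_*}\leq1$. If $h$ is even, sum \eqref{cauchy} over even $k\geq\tau+h_*$ to obtain
\[
e_h\leq b^{-6}+4b^{-6}J^{h_*}\leq b^{-5}.
\]
If $h$ is odd, \eqref{erec} gives $e_h\leq b^{-4}$. By induction, $U_h\in\mathcal B_h$ for all $h\geq\tau$. Consequently every half-step has a unique solution, and $\hat M^{(h)}=\fit(U_h)$.

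By \eqref{cauchy}, the even and odd subsequences converge to limits $\hat U_0\in\mathcal B_0$ and $\hat U_1\in\mathcal B_1$, which $\Phi$ exchanges. Each of $\fit(\hat U_0)$ and $\fit(\hat U_1)$ is therefore feasible for the least squares problem that defines the other. They have the same loss, so by uniqueness they are equal. Call their common value $\hat M$. For $h\geq\tau$,
\[
\|\hat M^{(h)}-\hat M\|_F\leq4Jb^{-6}(J\eta)^{h-\tau}\leq b^{-5}m^{-(h-\tau)/3}.
\]
Since $\tau\leq h_*+1$, part b follows.

\medskip\noindent\textbf{Step 4: Expansion of the limit.}
Let $\delta=\max_{h=0,1}\|\hat U_h-S_h\|_2$ and $\Xi=\hat M-M$. Lemma~\ref{local} gives $\delta\leq J\eta\delta+K^5\sigma\eta$. Hence
\[
\delta\leq2K^5\sigma\eta,\qquad \|E(\hat U_h)\|_2\leq K^3\sigma\eta,\qquad \|\Xi\|_F\leq J\delta+\|E(S_0)\|_2\leq K^{16}\sigma\eta .
\]
Since $\hat M\hat U_h=F(\hat U_h)\Gamma(\hat U_h)$, identity \eqref{gauge} says that $\Xi\hat U_h=E(\hat U_h)$. Thus
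\[
(\Xi-R)S_h=\Xi(S_h-\hat U_h)+\{E(\hat U_h)-E(S_h)\}+\{E(S_h)-RS_h\}.
\]
Using Lemma~\ref{local} and $\sigma\leq K$, we get $\|(\Xi-R)S_h\|_2\leq K^{23}\sigma\eta^2$. Every $B\in\mathcal V^n$ satisfies $\|\mathcal P_{\mathbb T}B\|_F^2\leq\|BS_0\|_2^2+\|BS_1\|_2^2$, so
\[
\|\mathcal P_{\mathbb T}(\Xi-R)\|_F\leq2K^{23}\sigma\eta^2 .
\]
The blocks of $\hat M$ are $\{S_1\Sigma+E(\hat U_0)\}_j\,\Gamma(\hat U_0)^{-1}\{S_0+(\hat U_0-S_0)\}_i^\top$. Three of the four terms in this product lie in $\mathbb T$, as does $M$. The fourth has norm at most $\|E(\hat U_0)\|_2\,\delta\leq K^{10}\sigma\eta^2$. Altogether,
\[
\|\Xi-\mathcal P_{\mathbb T}R\|_F\leq K^{24}\sigma\eta^2\leq\sigma m^{-0.99},
\]
which proves part c.
\end{proof}

\subsection{Proofs of Corollaries~\ref{exact} and \ref{noisy} and Theorem~\ref{sing}}

\begin{proof}[Proof of Corollary~\ref{exact}]
Apply Theorem~\ref{main} with $q=1$, $\sigma=0$ and $\Lambda=4\mu r\kappa\log n$. Condition \eqref{cond} holds because $m\leq d\leq n$.
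\end{proof}

\begin{proof}[Proof of Corollary~\ref{noisy}]
Given the counts, the terms in \eqref{defR} are independent. They are centered, because $X_i-M_i$ is orthogonal to $\mathcal V$ on every bin. Hence $\E\langle R,B\rangle_F^2\leq\sigma_0^2\|B\|_F^2/(nm)$. Sum over an orthonormal basis of $\mathbb T$, and then apply Theorem~\ref{main}c and Minkowski's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sing}]
In this proof, $C$ depends only on $q$, $r$ and $C_*$. By Taylor's formula on each bin, projection onto $\mathcal V$ changes each singular function by at most $Cd^{-q}$ in $\mathcal L^2$. It increases the supremum norm by at most a factor $q$. Thus, for large $n$, $M$ has rank $r$ and $\|X-M\|_F\leq Cd^{-q}$. The projection onto the span of $S_0$ is within $Cd^{-q}$ of $P$.

After a bounded change of scale, Assumptions~\ref{A1}--\ref{A3} hold with $\mu,\kappa,\sigma\leq C$. For large $n$, we have $d\leq n$, and \eqref{cond} holds with $\Lambda=C\log n$. Since $d^{-q}\leq m^{-1/2}$, Corollary~\ref{noisy} gives the second claim.

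For the first claim, $\hat P$ projects onto the span of $\hat U_0$, and $\hat U_0-S_0$ is orthogonal to $S_0$. So $\|\hat P-P\|_{\rm HS}\leq\sqrt2\|\hat U_0-S_0\|_2+Cd^{-q}$. On $\mathcal E$, contraction gives
\begin{equation}\label{onestep}
\|\hat U_0-S_0\|_2\leq2\|\Phi(\Phi(S_0))-S_0\|_2 .
\end{equation}
It therefore suffices to study two half-steps started at $S_0$.

Let $\hat a=F(S_0)$ be the scores obtained by regressing each subject on $S_0$, and let $\hat\zeta_e$ be the residuals of these regressions. By \eqref{center}, on $\mathcal E$ we have $\|\hat a\|_\infty\leq C$ and $\hat a=\Phi(S_0)\{\Sigma+o(1)\}$, with $\Phi(S_0)\in\mathcal B_1$. Hence the matrices $G_j$ formed from $\hat a$ satisfy $G_j\succeq I/4$. The normal equations give
\[
F(\hat a)_j=(S_0)_j+G_j^{-1}V_j,\qquad V_j=\frac1{np}\sum_{e\text{ in bin }j}\hat\zeta_e\,\psi(T_e)\hat a_{i(e)} .
\]
If $\|V\|_2\leq1/8$, formula \eqref{norm} below bounds the right side of \eqref{onestep} by $16\|V\|_2$.

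Let $P_i$ be the hat matrix of subject $i$'s regression. Its residual vector is $(I-P_i)\varepsilon_i+(I-P_i)\beta_i$, where $\varepsilon_i$ lists its errors and $\beta_i$ lists the values of $X_i-M_i$ at its times. Split $V=V^\varepsilon+V^\beta$ accordingly. Let $\mathcal F$ be generated by the counts, the times and the vectors $P_i\varepsilon_i$. Then $\hat a$ is $\mathcal F$-measurable. On an $\mathcal F$-measurable event containing $\mathcal E$, it is well defined and
\[
\max_j\frac1{np}\sum_{e\text{ in bin }j}|\psi(T_e)|^2|\hat a_{i(e)}|^2\leq C .
\]
Given $\mathcal F$, the vectors $(I-P_i)\varepsilon_i$ are independent centered Gaussians with covariance at most $CI$. So, on that event, $\E(\|V^\varepsilon\|_2^2\mid\mathcal F)\leq C/(np)=Cd/(nm)$. On the same event, the Cauchy--Schwarz inequality gives
\[
\|V^\beta\|_2^2\leq\frac C{nm}\sum_i|(I-P_i)\beta_i|^2\leq\frac C{nm}\sum_i|\beta_i|^2 .
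\]
The last expression has mean $C\|X-M\|_F^2$. Thus $\|V\|_2^2=O_P\{d/(nm)+d^{-2q}\}$, and the choice of $d$ completes the proof.
\end{proof}

\subsection{Proofs of Lemmas~\ref{data} to \ref{local}}\label{other}

\begin{proof}[Proof of Lemma~\ref{data}]
Here $C$ and $c$ are absolute constants, and $\ell=\log(nm)$. We use the matrix Bernstein inequality \citep[Theorem~6.2]{tropp}. If $\xi_a$ are independent centered symmetric matrices of order $n'$, with $\E\xi_a^k\preceq(k!/2)L^{k-2}V_a$ for all $k\geq2$, then
\[
\mathbb P\Big\{\lambda_{\max}\Big(\sum_a\xi_a\Big)\geq x\Big\}\leq n'\exp\Big\{-\frac{x^2/2}{\|\sum_aV_a\|_{\rm op}+Lx}\Big\}.
\]

Let $\xi_{ij}$ be one fixed coordinate of the blocks of $W$, of $N$, or of $R/\sigma$ when $\sigma>0$. Then $p\xi_{ij}$ is the centered version of a sum $\sum_ef_e$ over the cell, where $\E\exp(|f_e|/\Lambda^2)\leq2$. If $p>1$, split each Poisson cell into $\lceil p\rceil$ independent pieces. Otherwise treat the cell as one piece. For a piece with mean count $p'\leq1$,
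\[
\E\exp\Big(\Big|\sum_ef_e\Big|/\Lambda^2\Big)\leq1+2p',\qquad\text{so}\qquad \E\Big|\sum_ef_e\Big|^k\leq2p'k!\,\Lambda^{2k}.
\]
Centering multiplies the last bound by at most $2^k$.

Let $B^{ij}$ be deterministic matrices with at most $n$ rows and columns and operator norm at most one. Let $\nu\geq d$ bound the operator norms of $\sum B^{ij}(B^{ij})^\top$ and $\sum(B^{ij})^\top B^{ij}$. Apply Bernstein's inequality to the symmetric dilations and use $p\nu\geq1$. With probability at least $1-(nm)^{-20}$,
\[
\Big\|\sum\xi_{ij}B^{ij}\Big\|_{\rm op}\leq C\Lambda^2\ell\sqrt{\nu/p}.
\]
We apply this to the whole matrix $(\xi_{ij})$, to one line viewed as a vector, and to a weighted sum along one line. For fixed weights $|x_i|\leq1$, the results are
\begin{equation}\label{three}
\frac{\|(\xi_{ij})\|_{\rm op}}{\sqrt{nd}}\leq C\Lambda^3\eta,\qquad
\big(\avg_i\xi_{ij}^2\big)^{1/2}\leq C\Lambda^3\eta\sqrt d,\qquad
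\big|\avg_i\xi_{ij}x_i\big|\leq C\Lambda^3\eta .
\end{equation}
By Chernoff's bound, all line counts are at most twice their means, except with probability $2ne^{-m/3}$. Also $\max_e|f_e|\leq20\Lambda^2\ell$, except with probability $2(nm)^{-19}$. On these events, the average of $|\xi_{ij}|$ along every line is at most $C\Lambda^3$.

It follows that the operator $x\mapsto(\avg_i\xi_{ij}x_i)_j$ has norm at most $C\Lambda^3\lambda$ from $\|\cdot\|_s$ to $\|\cdot\|_{s'}$, in each of the four cases. Every coordinate of $WZ$ is a sum of at most $q$ such operators applied to coordinates of $Z$. Every coordinate of $H(Z)$ is a sum of at most $q^2$ such operators applied to products of two coordinates of $Z$. A product changes by at most $2u|z_i-z_i'|$ when $Z$ is replaced by $Z'$. There are at most $\Lambda^c$ coordinates, so \eqref{ops} follows for large $c_1$. In the same way, the last bound in \eqref{three} gives (b).

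It remains to bound $\|A\|_F$. If $p\geq1$, then $\|A\|_F\geq\rho_1-K\eta\geq1/2$, which suffices. Let $p<1$. Jensen's inequality, given the count, yields $\E|A_{ij}|^2\geq|M_{ij}|^2/p$. Hence $\E\|A\|_F^2\geq1/p$. The moment bound above gives $\E|A_{ij}|^4\leq\Lambda^cp^{-3}$, so $\operatorname{Var}(\|A\|_F^2)\leq\Lambda^c/(nmp^2)$. By Chebyshev's inequality, $\|A\|_F^2\geq1/(4p)$ except with probability $2\Lambda^c/(nm)$. Since $m\geq\Lambda^{C_0}$, the failure probabilities in (a) add up to at most $1/(4\Lambda)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{start}]
The two upper bounds follow from Gaussian tails and a union bound. For the lower bounds, let $\Omega$ be a standard Gaussian matrix with $r$ columns. Let $B\neq0$ be a fixed matrix whose singular values satisfy $\sigma_1(B)\leq4\kappa\sigma_r(B)$. Then
\[
\sum_{k\geq r}\sigma_k(B)^2\geq\frac{|B|^2}{16r\kappa^2}.
\]
The value $\smin(B\Omega)$ is at least $r^{-1/2}$ times the smallest distance from a column of $B\Omega$ to the span of the others. Given the others, a squared distance has the law of $\sum_a\lambda_a\chi_a^2$, where the $\chi_a$ are independent standard normals, $\lambda_a\geq0$ and $\sum_a\lambda_a\geq\sum_{k\geq r}\sigma_k(B)^2$. The exponential Markov inequality, with $\theta=1/(2x)$, gives
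\[
\mathbb P\Big(\sum_a\lambda_a\chi_a^2\leq x\sum_a\lambda_a\Big)\leq e^{\theta x}(1+2\theta)^{-1/2}\leq\sqrt{ex}.
\]
Taking $x=(16r\kappa/K)^2$, we find that $\smin(B\Omega)\geq4|B|/K$ except with probability $27r^2\kappa/K$.

Apply this with $B=I_r$, with $B=d^{-1/2}I_{qd}$, and with $B$ equal to $\sqrt p$ times the matrix of the operator $A$ in orthonormal bases. These choices give $g$, $Z_0$ and $\eta^{-1}AZ_0$. In the third case, the condition on singular values follows from \eqref{ops} and Weyl's inequality. In all three cases, $|B|\geq1/2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lip}]
Write $y_j=(AZ)_j$, and use primes for quantities formed from $Z'$. The resolvent identity gives
\[
Q_j-Q_j'=-(H_j-H_j')G_j^{-1}y_j+H_j'(G_j')^{-1}(G_j-G_j')G_j^{-1}y_j-H_j'(G_j')^{-1}(A\Delta)_j .
\]
If both inverses have operator norm at most $\gamma$, and $\gamma|H_j'|\leq1$, then
\begin{equation}\label{diff}
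|Q_j-Q_j'|\leq2\gamma|y_j|\,|H_j-H_j'|+\gamma^2|y_j|\,|H_j'|\,|\Gamma-\Gamma'|+\gamma|H_j'|\,|(A\Delta)_j| .
\end{equation}
For quiet arrays we may take $\gamma=2D$, and $|\Gamma-\Gamma'|\leq2D\|\Delta\|_1$. Thus
\[
|Q_j-Q_j'|\leq4D^2\eta|H_j-H_j'|+8D^5\eta^2\|\Delta\|_1+2D^2\eta|(A\Delta)_j| .
\]
By \eqref{Mbound} and \eqref{ops},
\[
\|Q-Q'\|_1\leq\|\Delta\|_1,\qquad \|Q-Q'\|_2\leq\eta\|\Delta\|_2+D^3\eta\|\Delta\|_1 .
\]
The three claims follow on adding the bounds $\|M\Delta\|_\infty\leq K\|\Delta\|_1$, $\|W\Delta\|_1\leq K\|\Delta\|_1$ and $\|W\Delta\|_2\leq K\eta\|\Delta\|_2$, as appropriate.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{signal}]
For $k<h_*$, let $\mathcal G_k$ be the set of starts for which $Z_0,\dots,Z_k$ are quiet. Put
\[
\omega_k=\eta^{-1}\langle S_{k+1},E(Z_k)\rangle .
\]
The set $\mathcal G_k$ is symmetric, and $\omega_k$ is an odd function of $Z_0$. For two starts in $\mathcal G_k$, Lemma~\ref{lip} gives
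\[
|\omega_k-\omega_k'|\leq2D^3\|Z_k-Z_k'\|_2\leq2D^3(4K/\eta)^k\|Z_0-Z_0'\|_2 .
\]
The norm $\|Z_0-Z_0'\|_2$ is $d^{-1/2}$ times the Euclidean norm of the entries. So every entry of $\omega_k$ is Lipschitz on $\mathcal G_k$, with Euclidean constant $L_k=2D^3(4K)^ks_k$.

If $\mathcal G_k$ is nonempty, extend such an entry to an $L_k$-Lipschitz function $f$ on the whole space. Then replace $f(z)$ by $\{f(z)-f(-z)\}/2$. The new function is $L_k$-Lipschitz, agrees with the entry on $\mathcal G_k$, and has Gaussian mean zero. By Gaussian concentration \citep[Theorem~5.6]{blm}, its absolute value exceeds $KL_k$ with probability at most $2e^{-K^2/2}$. This argument needs no lower bound on the probability of $\mathcal G_k$.

Hence, except with probability $2r^2h_*e^{-K^2/2}\leq1/(4\Lambda)$, we have $|\omega_k|\leq rKL_k\leq D^4s_k$ for every $k<h_*$ such that $Z_0\in\mathcal G_k$. By \eqref{MZ},
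\[
\frac{\langle S_{k+1},Z_{k+1}\rangle}{s_{k+1}}=\Sigma\,\frac{\langle S_k,Z_k\rangle}{s_k}+\frac{\omega_k}{s_{k+1}} .
\]
The last term has norm at most $D^4\eta$. After $h$ steps, the accumulated error is at most $h\kappa^hD^4\eta\leq D^5\eta$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{rank}]
Fix a unit vector $c\in\mathbb R^r$. Put $x_k=Z_kc$, $y_k=\eta^{-1}Ax_k$, $\theta_k=\|y_k\|_2/\|x_k\|_2$ and $\epsilon=D^4\eta$. We show by induction that, for $k\leq h$,
\[
\|x_k\|_2\geq K^{-3k-1},\qquad \theta_k\geq(1-2\epsilon)^kK^{-2}.
\]
Lemma~\ref{start} gives the case $k=0$. Assume both bounds for some $k<h$. Since $h_*\epsilon\leq1/4$, we have $\|y_k\|_2\geq K^{-3k-3}/2\geq2/D$. As $Z_k$ is quiet, \eqref{Qsize} gives
\[
\|x_{k+1}-y_k\|_2\leq2D^3\eta\leq\epsilon\|y_k\|_2 .
\]
In particular, $\|x_{k+1}\|_2\geq K^{-3k-4}$. Because the two actions of $A$ are adjoint,
\[
\|y_{k+1}\|_2\|x_k\|_2\geq\langle y_{k+1},x_k\rangle=\langle x_{k+1},y_k\rangle\geq(1-\epsilon)\|y_k\|_2^2 .
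\]
Therefore $\theta_{k+1}\geq\theta_k(1-\epsilon)/(1+\epsilon)\geq(1-2\epsilon)\theta_k$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{local}]
(a) With $S=S_h$,
\begin{equation}\label{norm}
\mathcal N(S\Theta+V)=S+(V-S\langle S,V\rangle)(\Theta+\langle S,V\rangle)^{-1}.
\end{equation}
Since $|\langle S,V\rangle|\leq\|V\|_2\leq1/2$, the inverse has operator norm at most $2$. The linear map $V\mapsto V-S\langle S,V\rangle$ has norm at most $1+K$ in both norms. By the resolvent identity, the Lipschitz constant is at most $4(1+K)\leq K^2$.

(b) Let $Z,Z'\in\mathcal B_h$. Then $\Gamma(Z)=I+\Gamma(Z-S_h)\succeq I$ and $\|Z\|_\infty\leq2K$. By \eqref{MZ}, $MZ=S_{h+1}\Sigma$, so $A\Delta=W\Delta$. From \eqref{Mbound}, \eqref{ops} and \eqref{fixed},
\[
\|H(Z)\|_\infty\leq K^3\eta+2K^2/b\leq1/2,\qquad \|H(Z)\|_2\leq4K^3\eta,\qquad \|AZ\|_\infty\leq4K^2 .
\]
Thus $G_j\succeq I/2$, and \eqref{diff} with $\gamma=2$ gives
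\[
|Q_j-Q_j'|\leq16K^2|H_j-H_j'|+64K^3|H_j'|\,\|\Delta\|_1+|(W\Delta)_j| .
\]
Applying \eqref{ops}, we obtain
\begin{equation}\label{Elip}
\|E(Z)-E(Z')\|_2\leq K^8\eta\|\Delta\|_2,\qquad \|E(Z)-E(Z')\|_\infty\leq K^8\|\Delta\|_\infty .
\end{equation}

At $Z=S_h$, the regression model is exact apart from the errors $\zeta_e$. Hence $E(S_h)_j=G_j^{-1}(RS_h)_j$, and $E(S_h)_j-(RS_h)_j=-H_jE(S_h)_j$. Together with \eqref{fixed}, this proves the first two bounds in \eqref{center}.

It follows from \eqref{Elip} that $\|E(Z)\|_\infty\leq2K^3\eta+K^8/b\leq1/2$ on $\mathcal B_h$. Since $\Phi(Z)=\mathcal N\{S_{h+1}\Sigma+E(Z)\}$, part (a) gives the last bound in \eqref{center} and both Lipschitz bounds for $\Phi$.

Finally, $F(Z)=\{S_{h+1}\Sigma+E(Z)\}\Gamma(Z)^{-1}$ satisfies $\|F(Z)\|_2\leq2K$ and $\|F(Z)-F(Z')\|_2\leq9K^2\|\Delta\|_2$. Therefore
\[
\|\fit(Z)-\fit(Z')\|_F\leq(18K^3+2K)\|\Delta\|_2\leq J\|\Delta\|_2 .\qedhere
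\]
\end{proof}

\end{document}
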